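\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\cl}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Ring class characters and the generic Selmer rank of Hida families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an imaginary quadratic field in which $p$ is inert. We determine the rank of the big Selmer group of a non-CM Hida family over the ring class fields of $K$, character by character, in both the definite and the indefinite setting of Longo and Vigni. No non-vanishing hypothesis is needed: we prove that their twisted big Heegner classes are non-torsion, and that their theta elements vanish only when a root number forces it. For characters of order at most two the same holds when $p$ splits. We also prove that the central Rankin--Selberg values attached to a fixed ring class character of order greater than two are non-zero for almost all newforms of fixed definite level and growing weight.
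\end{abstract}

\maketitle

\section{Introduction}

Longo and Vigni (\cite{LV}) constructed big Heegner points on towers of Shimura curves and used them to bound the Selmer groups of Hida families. Their bounds assume that these points are non-trivial. In this article we prove the non-triviality, and we extend the results to twists by ring class characters.

We keep the setting of \cite{LV}. Thus $p\nmid6N$, and $f\in S_k(\Gamma_0(Np),\omega^j)$ is an ordinary $p$-stabilized newform whose residual representation is absolutely irreducible and $p$-distinguished. Let $\cl R$ be the branch of the Hida family through $f$ and ${\bf T}^\dagger$ its self-dual Galois representation. An arithmetic prime $\p$ of $\cl R$ gives a form $f_\p$, a twist $f_\p^\dagger=f_\p\otimes\theta_\p^{-1}$ with trivial character, and a representation $V_\p^\dagger$. Almost all the $f_\p^\dagger$ have the same root number $w$.

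Let $K$ be imaginary quadratic, of discriminant $-D_K$ prime to $Np$ and character $\epsilon_K$. Write $N=N^+N^-$, where the primes dividing $N^+$ are split and those dividing $N^-$ are inert, and suppose $N^-$ square-free. We call $N$ \emph{definite} or \emph{indefinite} according as $N^-$ has an odd or an even number of prime factors. We assume that $\cl R$ has no complex multiplication, which is automatic if $N^->1$.

\subsection{Big Selmer groups}

Let $c$ be prime to $ND_Kp$, let $H_c$ be the ring class field of conductor $c$ and let $\chi$ be a character of $\Gal(H_c/K)$, with values in the coefficient ring of $f$. The constructions of \cite{LV} give an element $\cl L(f_\infty/K,\chi)\in\cl R$ in the definite case and a class $\kappa_c\in H^1(H_c,{\bf T}^\dagger)$ in the indefinite case. When we mention these two objects we make the assumptions under which they are defined (\cite[Assumptions 6.2, 6.3, 9.2]{LV}); we need those assumptions nowhere else.

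By \cite[Theorem 1.3]{LV}, Nekov\'a\v r's Selmer group $\wt H^1_f(K,{\bf T}^\dagger)$ is torsion in the definite case if $\cl L(f_\infty/K,{\bf1})\neq0$ and a further conjecture holds. By \cite[Theorem 1.6]{LV}, it has rank one in the indefinite case if the corestriction of $\kappa_1$ is not torsion. The latter result extends work of Howard (\cite{Ho1}). Related results (\cite{Ho2}, \cite{LV2}, \cite{Vi}) start from one specialization of minimal analytic rank. For $p$ split and $w=1$, the preprint \cite{LMW} states the non-triviality of the big Heegner class under further hypotheses; we do not use it.

If $\chi^2=1$ then $\Ind_K^\Q\chi=\eta\oplus\eta\epsilon_K$ for a Dirichlet character $\eta$ with $\eta^2=1$. The least order of vanishing allowed by the functional equations is
\[ \delta(\chi):=\begin{cases}1&\text{in the indefinite case},\\ 2&\text{in the definite case, if $\chi^2=1$ and $w\eta(-N)=-1$},\\ 0&\text{in the definite case otherwise}.\end{cases} \]

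\begin{teo}\label{main}
Suppose that $p$ is inert in $K$, or that $\chi^2=1$.
\begin{enumerate}
\item For all but finitely many arithmetic primes $\p$ of weight $2$, the function $L_K(f_\p^\dagger,\chi,s)$ vanishes to order exactly $\delta(\chi)$ at $s=1$.
\item The $\cl R$-module $\wt H^1_f(H_c,{\bf T}^\dagger)^\chi$ has rank $\delta(\chi)$, and $\wt H^1_f(H_c,V_\p^\dagger)^\chi$ has dimension $\delta(\chi)$ for all but finitely many arithmetic primes $\p$.
\item Let $\chi$ have conductor $c$. In the indefinite case $\sum_\sigma\chi(\sigma)^{-1}\kappa_c^\sigma$ is not $\cl R$-torsion. In the definite case $\cl L(f_\infty/K,\chi)\neq0$ if and only if $\delta(\chi)=0$.
\end{enumerate}
\end{teo}

This is proved in Section \ref{sec-hida}. Summing over $\chi$ gives

\begin{coro}
Let $p$ be inert in $K$. The rank of $\wt H^1_f(H_c,{\bf T}^\dagger)$ is $[H_c:K]$ in the indefinite case. In the definite case it is twice the number of $\chi$ with $\chi^2=1$ and $w\eta(-N)=-1$.
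\end{coro}

For $\chi={\bf1}$, Theorem \ref{main} makes \cite[Theorems 1.3 and 1.6]{LV} unconditional and proves \cite[Conjectures 9.6(2) and 10.3]{LV} for non-CM families. For $p$ inert it settles \cite[Conjectures 9.5 and 9.6]{LV} for all primitive $\chi$ of conductor prime to $ND_Kp$. These two conjectures need a correction: when $w=1$ they fail for the quadratic characters with $\eta(-N)=-1$, and among the characters just mentioned only for those.

One expects Theorem \ref{main} to hold also when $p$ splits and $\chi^2\neq1$. We do not prove this, and we do not address the main conjectures of \cite{LV}.

\subsection{The definite case}

From now on newforms have trivial character unless stated otherwise, and automorphic $L$-functions $L(s,\cdot)$ have centre $1/2$. The following result involves no prime $p$.

\begin{teo}\label{weight}
Let $N$ be definite, let $\chi$ be a ring class character of conductor prime to $N$, and let $\rho$ be an irreducible constituent of $\Ind_K^\Q\chi$. There are only $O(Y)$ newforms $g$ of level $N$ and weight at most $Y$ such that $L(s,g\times\rho)$ has root number $+1$ and $L(1/2,g\times\rho)=0$.
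\end{teo}

The total number of newforms is $\asymp Y^2$, and the root number is always $+1$ if $\chi^2\neq1$. For Rankin--Selberg $L$-functions, mollified moments give non-vanishing for a positive proportion (\cite{KMV}, \cite{WW}). For level one forms and their quadratic twists, see the recent results of Jin and Xue (\cite{Jin}, \cite{Xue}).

The proof has three steps. First, let $\ell$ be an inert prime. On a component of the $\ell$-adic Hecke algebra, the central values of a given local sign vanish either always or almost never. Second, by applying this at an inert prime $q$, we show that if the theorem fails for $\rho$ then it fails for the twist of $\rho$ by $\bigl(\frac\cdot q\bigr)$. As there are finitely many $\ell$-adic components, one of them then carries vanishing values for a positive proportion of these twists at once. Third, an analytic estimate rules this out.

\subsection{The indefinite case}

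Let $\mu$ be a character of $\Z_p^\times$ of conductor $p^n$ with $n\geq2$. Let $S(\mu)$ be the set of weight $2$ newforms of level $Np^{2n}$ whose component at $p$ is a principal series of inertial type $\mu\oplus\mu^{-1}$. It has $\asymp p^n$ elements.

\begin{teo}\label{depth}
Each of the following holds for all $g\in S(\mu)$, with a number of exceptions bounded independently of $\mu$.
\begin{enumerate}
\item If $p$ is inert, $N$ is definite and $\chi^2\neq1$, then $L_K(g,\chi,1)\neq0$.
\item If $p$ is inert and $N$ is indefinite, then $L_K'(g,\chi,1)\neq0$.
\item For a fixed $\eta$ with $\eta^2=1$ and conductor prime to $Np$, the order of $L(s,g\times\eta)$ at $1/2$ is at most one.
\end{enumerate}
\end{teo}

We deduce (2) from Theorem \ref{weight} in level $Np$. The link is a computation in the Lubin--Tate tower, which recovers the definite theta element from intersection numbers of Heegner points. It is in the spirit of the use of component groups by Bertolini and Darmon (\cite{BD}). Finally, the exceptional forms are permuted by Galois conjugation, an idea that goes back to Rohrlich (\cite{Ro}), whereas by a theorem of Hida (\cite{Hi}) the forms in a non-CM family have unboundedly many conjugates in $S(\mu)$.

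\section{Completed cohomology of towers of Shimura curves}

Fix a prime $\ell\geq5$ and an isomorphism $\mathbb C\simeq\bar\Q_\ell$. Let $\cl O$ be the ring of integers of a sufficiently large finite extension of $\Q_\ell$, with uniformizer $\varpi$. Put $G:=\PGL_2(\Q_\ell)$ and let $D$ be the quaternion division algebra over $\Q_\ell$.

\subsection{Multiplicities}

Let $G_0$ be $\PGL_2(\Z_\ell)$ or $D^\times/\Q_\ell^\times$. For $n\geq1$ let $G_n$ consist of the classes of $1+\ell^nX$ with $X$ integral of trace zero. Since $G_0$ has no non-trivial finite normal subgroup, the noetherian ring $\Lambda:=\cl O[\![G_0]\!]$ is prime (\cite{AB}). So its ring of fractions $\cl D$ is simple artinian. For a finitely generated $\Lambda$-module $\cl N$ and a finite-dimensional $\bar\Q_\ell$-representation $\sigma$ of $G_0$, put
\[ \rank\cl N:=\frac{\mathrm{length}(\cl D\otimes\cl N)}{\mathrm{length}(\cl D)},\qquad d_\sigma(\cl N):=\dim(\sigma\otimes\cl N)_{G_0}. \]

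For even $k\geq2$ let $W_k:=\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$. If $G_0=\PGL_2(\Z_\ell)$, let $T\subset G_0$ be the unramified non-split torus. A character $\mu$ of $\Z_\ell^\times$ or of $T$, of conductor $\ell^n$ with $n\geq2$, defines an irreducible representation of $G_0/G_n$ of dimension $(\ell\pm1)\ell^{n-1}$, which determines $\mu^{\pm1}$. We call it a \emph{principal type} or a \emph{cuspidal type}. It occurs, once, exactly in the principal series or supercuspidal representations of $G$ with the corresponding inertial type.

Call a function $e(\sigma)$ \emph{negligible} if it is bounded on these types, and $\sum_{k\leq Y}|e(W_k\otimes\eta)|=O(Y)$ for each character $\eta$ of $G_0$ with $\eta^2=1$. The next lemma is a variant of a bound of Harris (\cite{Ha}); see \cite{Fu} for sharper results in the weight aspect.

\begin{lemma}\label{count}
The function $d_\sigma(\cl N)-\rank\cl N\cdot\dim\sigma$ is negligible.
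\end{lemma}

\begin{proof}
If the rank is $a/b$, there are maps $\Lambda^a\to\cl N^b$ and $\cl N^b\to\Lambda^a$ with torsion cokernels. As $d_\sigma$ is right exact, we may suppose $\cl N$ torsion. We may then replace $G_0$ by $G_1$, and $\cl N$ by $\cl O[\![G_1]\!]/\cl O[\![G_1]\!]\alpha$ with $\alpha\not\equiv0\bmod\varpi$. Modulo $\varpi$, the graded ring of $\cl O[\![G_1]\!]$ is a polynomial ring in three variables. Hence $(\cl N/\varpi)_{G_n}$ has dimension $O(\ell^{2n})$.

A type of level $n$ has $\gg\ell^n$ Galois conjugates over $\cl O[1/\ell]$. All have dimension $\gg\ell^n$ and the same multiplicity in the original module, so this multiplicity is bounded.

On $G_1$, a linear combination of matrix coefficients of the $W_k$ with $k\leq Y$ is $\mathrm{Nrd}(1+\ell X)^{-Y}$ times a polynomial in $X$ of degree at most $2Y$. If it is $\cl O$-valued, its Mahler expansion shows that it is $G_n$-invariant modulo $\varpi$ once $\ell^{n-1}>2Y$. Therefore $\sum_{k\leq Y}(k-1)d_{W_k}(\cl N)=O(Y^2)$. Dyadic summation finishes the proof.
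\end{proof}

\subsection{Hecke algebras}

Suppose $\ell\nmid N$ and $G_0=\PGL_2(\Z_\ell)$. Let $B$ be the quaternion algebra of discriminant $N^-$, and $U$ the group of units away from $\ell$ of an adelic Eichler order of level $N^+$. For compact open $G'\subset G$, let $Y(G')$ be the finite set $B^\times\backslash\wh B^\times/\wh\Q^\times UG'$ in the definite case, and the Shimura curve of this level in the indefinite case. Put
\[ \cl M:=\varprojlim_nH_i\bigl(Y(G_n),\cl O\bigr),\qquad H:=\Hom^{\rm cont}_{\cl O}\bigl(\cl M,\cl O[1/\ell]\bigr), \]
with $i=0$ or $1$ respectively. The $\Lambda$-module $\cl M$ is finitely generated and embeds in a free module. This is clear for finite sets and open curves. For compact curves it follows from Poincar\'e duality (\cite{CE}), since $\Ext^1_\Lambda(\cl O,\Lambda)=0$.

Let $\T$ be the closure in $\mathrm{End}_\Lambda(\cl M)$ of the $\cl O$-algebra generated by the $T_r$ with $r\nmid N\ell$. It is an inverse limit of classical weight $2$ Hecke algebras. So it is reduced and carries a pseudocharacter of $G_\Q$ with cyclotomic determinant.

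The locally algebraic vectors of $H$ are classical (\cite{Em}). Their cuspidal part is $\bigoplus_\pi(\pi_\ell\otimes W_k)^{n(\pi)}$, where $\pi$ runs over the infinite-dimensional cuspidal representations with trivial central character and even weight $k$. Here $n(\pi)$ is the dimension of the $U$-invariants away from $\ell$ in the definite case, and twice this dimension in the indefinite case. The non-cuspidal part has negligible multiplicities. We view each $\pi$ with $n(\pi)>0$ as a $\bar\Q_\ell$-point of $\Spec\T$, with eigenspace $H[\pi]$ and self-dual Galois representation $V_\pi$.

We use the following results of Pa\v sk\=unas (\cite[Theorems 1.5 and 1.10, \S4]{Pa}). A finite product $\cl Z$ of pseudodeformation rings of $G_{\Q_\ell}$ acts functorially on $\cl M$ and its $G$-subquotients. There is an exact faithful functor $\mathrm m$, which detects finite length, such that $\mathrm m(\cl M)$ is a finitely generated $\cl Z$-module. An admissible unitary Banach representation of finite length, on which $\cl Z$ acts through the trace of an absolutely irreducible $V$, is a direct sum of copies of the irreducible representation $\Pi(V)$.

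\begin{prop}\label{components}
\begin{enumerate}
\item The ring $\T$ is noetherian, and $\cl M/\mathfrak m\cl M$ has finite length over $G$ for each maximal ideal $\mathfrak m$.
\item For all $\pi$ in a dense open subset of $\Spec\T[1/\ell]$, the representation $V:=V_\pi|_{G_{\Q_\ell}}$ is irreducible and $H[\pi]\simeq\Pi(V)^m$ with $1\leq m\leq n(\pi)$.
\item There are numbers $\nu_X>0$, indexed by the irreducible components $X$ of $\Spec\T[1/\ell]$, with the following property. For a constructible set $Z$, let $\nu(Z)$ be the sum of the $\nu_X$ such that $Z$ contains the generic point of $X$. Then
\[ \sum_{\pi\in Z}n(\pi)\dim\Hom_{G_0}(\sigma,\pi_\ell\otimes W_k)-\nu(Z)\dim\sigma \]
is negligible.
\end{enumerate}
\end{prop}

\begin{proof}
We first compare $\cl Z$ and $\T$, following the method of Emerton and Pan (\cite[\S3.5]{Pan}). Let $\pi$ have weight $2$ and a given principal type $\sigma$. If $V_\pi$ is reducible at $\ell$ then $\pi$ is a twist of an ordinary form, and by Hida theory there are $O(1)$ such $\pi$. Otherwise the universal unitary completion of $\pi_\ell$ is $\Pi(V_\pi|_{G_{\Q_\ell}})$, by \cite{BB}. For $\gamma\in G_{\Q_\ell}$, let $u$ be the difference between the traces of $\gamma$ in $\cl Z$ and in $\T$. We have shown that $u$ kills a subspace of bounded codimension in $\Hom_{G_0}(\sigma,H)$. By Lemma \ref{count} the module $u\cl M$ is torsion, hence zero. Thus $\cl Z$ acts through $\T$, and $\T$ is finite over $\cl Z$ because it acts faithfully on $\mathrm m(\cl M)$. This gives (1). It also gives the description of $H[\pi]$ on the open set $\Omega$ where the local pseudocharacter is absolutely irreducible; the bound on $m$ follows by taking locally algebraic vectors.

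Decompose $\cl D\otimes\cl M$ into indecomposable $\cl D\otimes\T$-modules. By Fitting's lemma each element of $\T$ is nilpotent or invertible on the $i$-th summand, and the nilpotent ones form a prime $\q_i$. Apply Lemma \ref{count} to $\cl M/I^j\cl M$ for an ideal $I$ and large $j$. Since $\T$ acts semisimply on classical vectors, we obtain (3) for closed sets, with the $\q_i$ in place of the generic points. It follows for constructible sets by additivity. In particular every $\q_i$ lies in $\Omega$.

Every minimal prime is a $\q_i$, since $\T$ acts faithfully on $\cl D\otimes\cl M$. Suppose that some $\q_j$ strictly contains a minimal prime $\q$. Choose $t\notin\q$ killing all the summands whose prime is not $\q$. Then $t\cl M/\q_jt\cl M$ is torsion. On the other hand, $\mathrm m(t\cl M)$ has non-zero fibre at every point of $V(\q)$. So for $\pi\in V(\q_j)\cap\Omega$ the dual of the fibre of $t\cl M$ is a non-zero closed subrepresentation of $H[\pi]$, and it contains $\pi_\ell\otimes W_k$. There are $\gg\dim\sigma$ such $\pi$ of each large principal type $\sigma$, which contradicts Lemma \ref{count}. Hence the $\q_i$ are exactly the minimal primes.
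\end{proof}

\section{Toric periods in families}

In this section $\ell$ is inert in $K$, so that $T\simeq K_\ell^\times/\Q_\ell^\times$.

\subsection{A local bound}

\begin{lemma}\label{two}
If $V$ is absolutely irreducible with cyclotomic determinant, then $\dim\Pi(V)^T\leq2$.
\end{lemma}

\begin{proof}
It suffices to prove this for the reduction of one lattice. By \cite[Theorem 1.1]{Pa}, the reduction is supersingular or has the constituents of a sum of two principal series.

A principal series has a line of $T$-invariants, since $T$ acts simply transitively on $\mathbb P^1(\Q_\ell)$. This settles the second case unless one of the two is reducible. Then, up to twist, the constituents are ${\bf1}$, $\mathrm{Sp}$ and an irreducible principal series $\pi_\alpha$. Choose a lattice whose reduction has socle $\pi_\alpha$, by taking the image in $\Pi(V)^*$ of a projective envelope of $\pi_\alpha^\vee$. One has $\Ext^1_G(\mathrm{Sp},\pi_\alpha)=0$ and $\dim\Ext^1_G(\mathrm{Sp},{\bf1})=1$ (\cite[\S10.1]{Pa}). So the quotient by $\pi_\alpha$ is the non-split extension of $\mathrm{Sp}$ by ${\bf1}$, which is a principal series.

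The restriction to $T$ of a supersingular representation was studied by Morra (\cite{Mo}); here is a direct proof of the bound. The representation is the cokernel of the injective Hecke operator $\cl T$ on $I=\mathrm{c\text-Ind}_{G_0}^G\bar\sigma$, where $\bar\sigma$ is a twist of $\mathrm{Sym}^r$ with $r\leq\ell-1$. Grade $I=\bigoplus I_n$ by distance in the tree, and write $\cl T=\cl T^++\cl T^-$ with $\cl T^\pm$ of degree $\pm1$. Any $\ell$ of the $\ell+1$ highest weight lines span $\bar\sigma$, and likewise for its dual. Hence $\cl T^-$ is surjective and $\cl T^+$ is injective.

The group $T$ is transitive on each sphere. For $n\geq1$ the stabilizer of a vertex is isomorphic to $\Z_\ell$ and acts on $\bar\sigma$ with a single Jordan block. So $H^0(T,I_n)$ and $H^1(T,I_n)$ have dimension one for $n\geq1$, and at most one for $n=0$. By the injectivity of $\cl T^+$, the cokernel of $\cl T$ on $H^0(T,I)$ is spanned by the lowest non-zero graded piece. Since $H^1(T,\cdot)$ is right exact and $\cl T^-$ is surjective, the kernel of $\cl T$ on $H^1(T,I)$ injects into the lowest non-zero graded piece. The long exact sequence gives the bound.
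\end{proof}

\subsection{Signs}

Let $\iota\in G_0$ be an involution which normalizes $T$ and does not lie in it. It splits the coinvariants as $\cl M_T=\cl M_T^+\oplus\cl M_T^-$. These are finitely generated $\T$-modules, by Proposition \ref{components}(1), the proof of Lemma \ref{two} and Nakayama's lemma. The fibre of $\cl M_T^\pm$ at $\pi$ is dual to $H[\pi]^{T,\pm}$.

If $\pi_\ell^T\neq0$, then $(\pi_\ell\otimes W_k)^T$ is a line, on which $\iota$ acts by a sign $s(\pi)$. For a principal series $\pi_\ell=\pi(\mu,\mu^{-1})$ the induced model gives
\begin{equation}\label{sign}
s(\pi)=\mu(-1)(-1)^{k/2-1}.
\end{equation}
The next result is an automorphic counterpart of the local sign decomposition of \cite{BKNO}.

\begin{prop}\label{one}
Each component $X$ contains a non-empty subset $X^\circ$, open in $\Spec\T[1/\ell]$, over which $\cl M_T^+$ and $\cl M_T^-$ are locally free of the same rank $n_X$. If $\pi\in X^\circ$ and $\pi_\ell^T\neq0$, then $n(\pi)=n_X$ and every vector in $H[\pi]^{T,s(\pi)}$ is classical.
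\end{prop}

\begin{proof}
Choose $X^\circ$ so that Proposition \ref{components}(2) holds on it and $\cl M_T^\pm$ is locally free of rank $a^\pm$. For $\pi$ as in the statement, Lemma \ref{two} gives
\[ a^++a^-\leq2m\leq2n(\pi)\leq2a^{s(\pi)}. \]
By \eqref{sign} and Proposition \ref{components}(3), both signs occur in $X^\circ$. So all these inequalities are equalities.
\end{proof}

\subsection{A dichotomy}

Let $N$ be definite and $\rho$ as in Theorem \ref{weight}, unramified at $\ell$. For $s=\pm1$, let $X^\circ(s)$ be the set of $\pi\in X^\circ$ with $\pi_\ell$ a principal series and $s(\pi)=s$. This set does not depend on $\rho$.

\begin{prop}\label{dich}
Either $L(1/2,\pi\times\rho)=0$ for all $\pi\in X^\circ(s)$, or $L(1/2,\pi\times\rho)\neq0$ for all $\pi\in X^\circ(s)$ outside a proper closed subset of $X$.
\end{prop}

\begin{proof}
If $\dim\rho=2$, consider the single pair $(K',\chi')=(K,\chi)$. If $\dim\rho=1$, consider all pairs $(K',\rho\circ\mathrm{N}_{K'/\Q})$, where $K'$ is imaginary quadratic with the same completions as $K$ at the primes dividing $N\ell$. Embed $K'$ in $B$. For each $b\in\wh B^\times$ whose $\ell$-component conjugates $K_\ell'^\times$ onto $T$, the period
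\[ \varphi\longmapsto\int_{K'^\times\wh\Q^\times\backslash\wh K'^\times}\chi'(t)\varphi(tb)\,dt \]
is a finite sum on $H^T$. So it defines an element of $\cl M_T[1/\ell]$.

For $\pi\in X^\circ(s)$, the local root numbers of $\pi_{K'}\otimes\chi'$ single out the algebra $B$. By Waldspurger's theorem (\cite[Theorem 1.4]{YZZ}), some period attached to $(K',\chi')$ is non-zero on the classical vectors of $H[\pi]^T$ if and only if $L(1/2,\pi\times\Ind\chi')\neq0$. If $\dim\rho=1$, this value is $L(1/2,\pi\times\rho)L(1/2,\pi\times\rho\epsilon_{K'})$, and the two factors have the same root number. When that root number is $+1$, the second factor is non-zero for some $K'$ with the prescribed completions (\cite[Theorem B]{FH}).

So in both cases $L(1/2,\pi\times\rho)\neq0$ if and only if one of our periods is non-zero on the classical vectors. By Proposition \ref{one}, this means that its component in $\cl M_T^s$ is non-zero at $\pi$. The common zero locus of these sections of a vector bundle is closed in $X^\circ$.
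\end{proof}

\section{Simultaneous vanishing of quadratic twists}

Let $\rho$ be as in Theorem \ref{weight}, of dimension $d$ and conductor $C$, with $L(s,\rho)=\sum\lambda(m)m^{-s}$. Fix a prime $\ell\nmid NC$ and put $\eta_q:=\bigl(\frac\cdot q\bigr)$. Let $M$ tend to infinity along some sequence, and let $\cl Q$ be a set of primes in $[M,2M]$ with $|\cl Q|\gg M/\log M$. Let $A$ be a large absolute constant and $Q$ the even power of $\ell$ with $M^A\leq Q<\ell^2M^A$.

\begin{prop}\label{analytic}
Let $\cl S$ be the set of weight $2$ newforms $g$ of level $NQ$ such that, for every $q\in\cl Q$, the function $L(s,g\times\rho\eta_q)$ has root number $+1$ and vanishes at $1/2$. Then $|\cl S|=o(Q)$.
\end{prop}

\subsection{A mean square estimate}

Write $z=u+iv$, $g=\sum\lambda_g(m)\sqrt m\,e(mz)$ and $h_q:=\sum\lambda(m)\eta_q(m)e(mz)$. If $d=2$, then $h_q$ is a cuspidal newform of weight one, level $Cq^2$ and character $\epsilon_K$. Put
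\[ S_q(g;v):=4\pi v\int_0^1g\overline{h_q}\,du=4\pi v\sum_m\lambda_g(m)\lambda(m)\eta_q(m)\sqrt m\,e^{-4\pi mv}. \]
For weight one forms, let $\langle h,h'\rangle$ be the mean value of $vh\overline{h'}$. By the Rankin--Selberg method, $\langle h_q,h_q\rangle\ll1$.

\begin{lemma}\label{matrix}
Let $d=2$ and let $\gamma\in\Gamma_0(C)$ have lower left entry $c$. Then $\langle h_q|\gamma,h_{q'}\rangle=0$ for $q\neq q'$. For $q=q'$ this number is $0$ if $q\nmid c$, is $O(q^{-1/2})$ if $q\,\|\,c$, and is $O(1)$ in general.
\end{lemma}

\begin{proof}
The trace of the newform $h_q$ to level $Cq$ is zero. So $h_q$ is orthogonal to all forms of level prime to $q$, such as $h_{q'}|\gamma^{-1}$.

The function $m(\gamma)=\epsilon_K(\gamma)\langle h_q|\gamma,h_q\rangle/\langle h_q,h_q\rangle$ is bi-invariant under $\Gamma_0(Cq^2)$ and has mean zero on each coset of $\Gamma_0(Cq)$. The matrices with $q\nmid c$ form one double coset, so $m$ vanishes there. Those with $q\,\|\,c$ form two, with values $m_\pm$. On the lower unipotent matrices modulo $q^2$ with $q\mid c$, we obtain a positive definite function on $\mathbb F_q$ with sum zero. It equals $1$ at $0$, $m_+$ on the non-zero squares and $m_-$ elsewhere. Thus $m_++m_-=-2/(q-1)$. Its Fourier transform is non-negative and the Gauss sum has modulus $\sqrt q$, so $|m_+-m_-|\ll q^{-1/2}$.
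\end{proof}

Put $y_*:=Q^{-d/2}M^{-d-1/4}$. The next proof uses the spectral gap of Hecke operators in the manner of \cite{MV}.

\begin{lemma}\label{top}
Let $y_*\leq y\leq M^{-2}$, and let $\psi_q$ be bounded real measurable functions supported in $[y,2y]$, with $|\psi_q|\leq1$. Then, summing over the weight $2$ newforms of level $NQ$,
\[ \sum_g\Bigl|\sum_{q\in\cl Q}\int\psi_q(v)S_q(g;v)\frac{dv}v\Bigr|^2\ll Q^{1+\varepsilon}M^{7/4}. \]
\end{lemma}

\begin{proof}
Let $P$ be the weight $2$ Poincar\'e series on $\Gamma_0(NCQ)$ of the periodic function $F=\sum_q\psi_q(v)h_q(z)$. The inner sum is $4\pi$ times the Petersson product of $g$ and $P$. Since $\|g\|^2\ll Q^{1+\varepsilon}$, Bessel's inequality reduces us to proving $\|P\|^2\ll Q^\varepsilon M^{7/4}$. Unfold $\|P\|^2$ and sort the terms by the lower row $(c,b)$ of $\gamma\in\Gamma_0(NCQ)$.

The term $c=0$ is $\iint|F|^2du\,dv$. Heath-Brown's large sieve (\cite{HB}) states that, for $|w_q|\leq1$,
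\begin{equation}\label{hb}
\sum_{k\leq R\text{ square-free}}\Bigl|\sum_{q\in\cl Q}w_q\eta_q(k)\Bigr|^2\ll(MR)^\varepsilon(M+R)|\cl Q|.
\end{equation}
Apply Parseval's identity and write $m=kj^2$. The term is then $\ll Q^\varepsilon(M^2y^{1/2}+M)\ll Q^\varepsilon M$.

A term with $c>0$ vanishes unless $1/2\leq|cz+b|^2\leq2$ somewhere on the support, which forces $c\leq2/y$. If $d=1$ there is no such term. Let $d=2$, so that $c/Q\ll M^{9/4}$. Put $\Phi_\gamma:=v(h_q|\gamma)\overline{h_{q'}}$. The contribution of $(q,q',c)$ is
\[ \iint\sum_{b\in(\Z/c)^\times}\Phi_\gamma(\zeta-b/c)\,\frac{\psi_{q'}(v)\psi_q(v/|c\zeta|^2)}{c\zeta}\,\frac{du\,dv}v,\qquad\zeta=u+iv, \]
where the integral is over the upper half-plane. The weight has total mass $O(1/c)$.

We claim that replacing each $\Phi_\gamma$ by its mean value changes this by $O(M^{O(1)}Q^{-1/4})$. Write $c=Q'c'$ with $Q'$ a power of $\ell$ and $\ell\nmid c'$, and put $R=Cq^2q'^2$. Take $b=Rc'b_1+Q'b_2$, with $b_1$ and $b_2$ running over the reduced classes modulo $Q'$ and $c'$. Then $\Phi_\gamma$ depends only on $b_2$. Let $\Phi(z)$ be $\Phi_\gamma(Rz-b_2/c')$ minus its mean value. It is bounded by $M^{O(1)}$, and invariant under $\Gamma_1(R')$ for some $R'\leq M^{O(1)}$ prime to $\ell$. With $z=Q'\zeta/R$, the sum over $b_1$ is
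\[ (U_{Q'}\Phi)(z)-(U_{Q'/\ell}\Phi)(z/\ell),\qquad(U_n\Phi)(z):=\sum_{a\bmod n}\Phi\Bigl(\frac{z+a}n\Bigr). \]
Now $(U_n\Phi)(z)=(T_n\Phi)(z)-(T_{n/\ell}\langle\ell\rangle\Phi)(\ell z)$. On functions of mean zero, the unnormalized Hecke operator $T_n$ has $L^2$-norm $O(n^{3/4})$ (\cite{KS}). The range of $z$ satisfies $|z|\ll1$ and $\mathrm{Im}\,z\geq M^{-O(1)}$, so it covers the modular curve at most $M^{O(1)}$ times. The change of variables contributes a factor $R/Q'$, and the claim follows from the Cauchy--Schwarz inequality.

For large $A$ the total error is $O(1)$. By Lemma \ref{matrix}, the mean values contribute
\[ \ll\sum_{q\in\cl Q}M^{9/4}\bigl(q^{-3/2}+q^{-2}\bigr)\ll M^{7/4}.\qedhere \]
\end{proof}

\subsection{Proof of Proposition \ref{analytic}}

We have
\[ L(s,g\times\rho\eta_q)=Z_q(2s)\sum_m\lambda_g(m)\lambda(m)\eta_q(m)m^{-s}. \]
Here $Z_q=1$ if $d=1$, and $Z_q$ is $L(s,\epsilon_K)$ without its Euler factors at $N\ell Cq$ if $d=2$. The completed $L$-function is $X_q^s\Gamma(s+1/2)^dL(s)$ with $X_q\asymp Q^{d/2}M^d$. For $g\in\cl S$, the functional equation and the vanishing at $1/2$ give
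\[ \int_0^\infty k_q(v)S_q(g;v)\frac{dv}v=0,\qquad k_q(v):=\frac1{2\pi i}\int_{(2)}(4\pi X_qv)^s\,\Gamma(1+s)^{d-1}\frac{Z_q(1+2s)}{Z_q(1)}e^{s^2}\frac{ds}s. \]
Shifting the contour shows that $k_q(v)=1+O((X_qv)^{-1/4})$, and that $k_q(v)\ll_j(X_qv)^j$ for every $j>0$. Define
\[ A_q(g;y):=\int_y^\infty S_q(g;v)\frac{dv}v=\sum_m\frac{\lambda_g(m)\lambda(m)\eta_q(m)}{\sqrt m}e^{-4\pi my}. \]
For $g\in\cl S$ and $M^{-6}\leq y\leq M^{-2}$, trivial bounds give $A_q(g;y)=-\int_{y_*}^yk_qS_q\,dv/v+O(M^{-1})$. Split the integral dyadically and apply Lemma \ref{top}. For real $|w_q|\leq1$ we get
\begin{equation}\label{small}
\sum_{g\in\cl S}\Bigl|\frac1{|\cl Q|}\sum_{q\in\cl Q}w_qA_q(g;y)\Bigr|^2\ll QM^{-1/5}.
\end{equation}

Fix $x>NC\ell$, and call $m$ \emph{rough} if it has no prime factor $\leq x$. Put $\beta(m):=|\cl Q|^{-1}\sum_q\eta_q(m)$ and
\[ R(g):=\sum_{m\text{ rough}}\frac{\lambda_g(m)\lambda(m)\beta(m)}{\sqrt m}e^{-4\pi m/M^6}. \]
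We show that $R(g)$ is close to $0$ for most $g\in\cl S$, and close to $1$ for most $g$.

Let $\sum\nu_g(a)a^{-s}$ be the inverse of the product of the Euler factors of $\sum\lambda_g(m)\lambda(m)m^{-s}$ at the primes $\leq x$. Its coefficients are $O_x(1)$ and are supported on products of these primes. We have
\[ R(g)=\sum_a\frac{\nu_g(a)}{\sqrt a}\,\frac1{|\cl Q|}\sum_q\eta_q(a)A_q(g;aM^{-6}). \]
The terms with $a>M^4$ contribute $O_x(M^{-1+\varepsilon})$, and \eqref{small} applies to the others. Hence
\begin{equation}\label{zero}
\sum_{g\in\cl S}|R(g)|^2=o(Q).
\end{equation}

Next, truncate $R(g)$ at $m\leq M^7$ and sum $|R(g)-1|^2$ over an eigenbasis of $S_2(\Gamma_0(NQ))$. For $n$ prime to $N\ell$, the Eichler--Selberg trace formula (see \cite{MS}) shows that the mean of $\lambda_g(n)$ is $n^{-1/2}$ if $n$ is a square and $0$ otherwise, with error $O(n^{O(1)}Q^{-1/4})$. By the Hecke relations, only pairs $m=kj^2$, $m'=kj'^2$ with the same square-free part have a main term, and it is $\ll(kjj')^\varepsilon(j,j')^2/jj'$. Also $|\beta(kj^2)|\leq|\beta(k)|+O(|\cl Q|^{-1})$. The sum $\sum_{j,j'}(j,j')^2(jj')^{-2+\varepsilon}$ converges, and its part with $j,j'>x$ is $O(x^{-1/2})$. So the mean of $|R(g)-1|^2$ is
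\[ \ll x^{-1/2}+\sum_{x<k\leq M^7\text{ square-free}}|\beta(k)|^2k^{-1+\varepsilon}+o(1). \]
By \eqref{hb}, the terms with $k>M^{1/4}$ contribute $o(1)$. The large sieve for sequences supported on primes (\cite[Th\'eor\`eme 8]{Bo}) gives
\[ \sum_{k\leq M^{1/4}\text{ square-free}}|\beta(k)|^2\ll\frac M{|\cl Q|\log M}\ll1. \]
Thus the mean is $O(x^{-1/2})+o(1)$, with an implied constant independent of $x$. With \eqref{zero} this gives $\limsup|\cl S|/Q\ll x^{-1/2}$. Now let $x\to\infty$. \qed

\section{Non-vanishing: the definite case}

Let $N$ be definite and let $\ell\geq5$ be inert, with $\ell\nmid NC$. Call a component $X$ \emph{new} if $n_X=1$. By Proposition \ref{one}, a point of $X^\circ(s)$ has tame conductor $N$ if and only if $X$ is new. In that case the Atkin--Lehner involution at $N$ acts on the line bundle $\cl M_T^s|_{X^\circ}$ by a constant sign. By \eqref{sign}, the root number of $L(s,\pi\times\rho)$ is then constant on $X^\circ(s)$.

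Say that $(X,s)$ is \emph{bad for $\rho$} if $X$ is new, this root number is $+1$, and the first alternative of Proposition \ref{dich} holds. Let $E_\rho(Y)$ be the number of forms counted in Theorem \ref{weight}. Propositions \ref{components}(3) and \ref{dich}, applied to the $W_k$, show that for \emph{every} such $\ell$
\begin{equation}\label{alt}
E_\rho(Y)\gg Y^2\ \text{ if some $(X,s)$ is bad for $\rho$},\qquad E_\rho(Y)=O(Y)\ \text{ otherwise}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{weight}]
Suppose that the theorem fails for $\rho$. Let $q\geq5$ be any inert prime not dividing $NC$. By \eqref{alt}, some $q$-adic pair $(X,s)$ is bad for $\rho$. Apply Proposition \ref{components}(3) to $W_k\otimes(\eta_q\circ\det)$, with $k$ in the class modulo $4$ for which \eqref{sign} gives the sign $s$. We find $\gg Y^2$ points of $X^\circ(s)$ of weight at most $Y$ and of the form $g\otimes\eta_q$, with $g$ a newform of level $N$. Hence $E_{\rho\eta_q}(Y)\gg Y^2$.

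Now fix one prime $\ell$. By \eqref{alt}, for every $q\neq\ell$ as above some $\ell$-adic pair is bad for $\rho\eta_q$. There are finitely many pairs. So for a sequence $M\to\infty$, a single pair $(X,s)$ is bad for $\rho\eta_q$ for all $q$ in a set $\cl Q\subset[M,2M]$ with $|\cl Q|\gg M/\log M$.

Write $Q=\ell^{2n}$. There are $\gg\ell^n$ principal types of level $n$ with $\mu(-1)=s$. By Proposition \ref{components}(3), each gives $\gg\ell^n$ points of $X^\circ(s)$. These are $\gg Q$ newforms of weight $2$ and level $NQ$, and they all lie in $\cl S$. This contradicts Proposition \ref{analytic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{depth}(1)]
Take $\ell=p$ and $\rho=\Ind\chi$. By Theorem \ref{weight} and \eqref{alt}, no pair is bad. So the exceptional forms lie in a nowhere dense closed subset of $\Spec\T[1/p]$. Proposition \ref{components}(3) bounds their number in each type.
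\end{proof}

\section{Non-vanishing: the indefinite case}

In this section $N$ is indefinite, $\ell=p$ is inert, and $\chi$ has conductor $c$.

\subsection{Heegner classes}

Let $Y_n$ be the compactification of $Y(TG_n)$. It is geometrically connected; let $J_n$ be its Jacobian. Choose a compatible system of Heegner points $x_n\in Y_n(H_c)$ of conductor $c$ whose level structure at $p$ is $K_p$-linear. Put
\[ y_n:=\sum_{\sigma\in\Gal(H_c/K)}\chi(\sigma)x_n^\sigma,\qquad y_n^s:=y_n+s\,\iota y_n. \]
Fix a prime $r\nmid Np$ which splits completely in $H_c$, and put $E:=T_r-r-1$. This operator produces divisors of degree zero and is non-zero at every cuspidal point. By the Eichler--Shimura relation it kills the $p$-power torsion of $J_n(H_c)$.

\begin{lemma}\label{dich2}
After shrinking $X^\circ$, one of the following holds for all $\pi\in X^\circ$ of weight $2$ with $\pi_p^T\neq0$ and $s(\pi)=s$ simultaneously:
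\begin{enumerate}
\item the $\pi$-component of $Ey_n^s$ in $J_n(H_c)\otimes\bar\Q_p$ is zero for all $n$;
\item it is non-zero for large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cl J:=\varprojlim\mathrm{Ta}_p(J_n)\otimes\cl O$. The cokernel of $\cl M_T\to\cl J$ is a quotient of the pro-$p$ part of $T$ tensored with $\cl O$. So $\cl J$ is finitely generated over $\T$, and the map is surjective over $X^\circ$ once we remove finitely many points. By Proposition \ref{one}, the fibre of $\cl J^s$ at $\pi$ is then the $\pi$-component of the rational Tate module of $J_n$, for large $n$.

Let $\cl N$ be the quotient of $\cl J^s$ by the prime of $X$, and $\cl G$ the Galois group of the maximal extension of $H_c$ unramified outside $Np$. The Kummer classes of the $Ey_n^s$ define an element of $H^1(\cl G,\cl N)$. The complex $R\Gamma(\cl G,\cl N)$ has bounded, finitely generated cohomology and commutes with derived base change (\cite[Ch.~4]{Ne1}). Shrink $X^\circ$ so that $\cl N$ and the $H^i(\cl G,\cl N)$ are locally free; then $H^1$ commutes with passage to fibres. After shrinking again, our element vanishes everywhere or nowhere. We conclude by the injectivity of the Kummer map.
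\end{proof}

\subsection{Intersections in the Lubin--Tate tower}

Let $\cl W$ be the ring of Witt vectors of $\bar{\mathbb F}_p$, and $\cl F$ the formal group of height two over $\bar{\mathbb F}_p$, with endomorphism ring $\cl O_D$. Let $A_n$ be its deformation ring with Drinfeld level $p^n$ structure. It is regular, and the universal basis $x,y$ is a system of parameters (\cite[Ch.~5]{KM}).

Let $\cl C:=\{\tau\in\cl O_D:\tau^2=-D_K\}$. It is the union of two sets $\cl C^\pm$, according to the action on the tangent space. For $\tau\in\cl C$, let $\cl F_\tau$ be the canonical lift of $(\cl F,\tau)$ to $\cl W$, and $P$ a point of order $p^n$ on it. Then $P$ is a uniformizer of a totally ramified extension $\cl W_n$ of $\cl W$ of degree $e=(p^2-1)p^{2n-2}$. The basis $(P,\tau P)$ defines a divisor $Z_\tau\simeq\Spec\cl W_n$ in $\Spec A_n$. Much more general intersection formulas are proved in \cite{Li} and \cite{Di}; we need only a congruence.

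\begin{lemma}\label{inter}
Every vertical prime divisor meets $Z_\tau$ with multiplicity one. For $\tau'\neq\pm\tau$ one has $Z_\tau\cdot Z_{\tau'}\equiv\deg(\tau-\tau')\pmod{p^{2n-2}}$.
\end{lemma}

\begin{proof}
A vertical prime divisor has an equation $[a]x+[b]y=0$ in the universal formal group, with $(a,b)$ primitive. On $Z_\tau$ the left side is the uniformizer $(a+b\tau)P$.

Modulo $p$, the deformation over $Z_\tau$ is constant and $Z_\tau$ is given by $x^e=0$, $y=\tau(x)$. So the special fibre of $Z_\tau\cap Z_{\tau'}$ has length $\min(e,\deg(\tau-\tau'))$. Hence $Z_\tau\cdot Z_{\tau'}=\deg(\tau-\tau')$ if this degree is less than $e$.

Otherwise $\tau\equiv\tau'\bmod p^n$. Pull back the section $\cl F_{\tau'}$ of $\Spec A_0$. Its intersection number with $Z_\tau$ is a multiple of $e$. The pullback is the sum of the divisors defined by the bases $(P,\upsilon P)$, where $\upsilon\in\Z_p[\tau']/p^n$ and $\upsilon\bmod p\notin\mathbb F_p$. If $\upsilon-\tau'$ is $p^i$ times a unit with $i<n$, the preceding computation gives the intersection number $p^{2i}$. The number of such $\upsilon$ is divisible by $p^{2(n-i-1)}$. So the remaining term $Z_\tau\cdot Z_{\tau'}$ is divisible by $p^{2n-2}$, and so is $\deg(\tau-\tau')$.
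\end{proof}

\begin{lemma}\label{potential}
If $\nu$ is an $\cl O$-valued measure on $\cl C^+$ and $\int\deg(\tau-\upsilon)\,d\nu(\upsilon)$ does not depend on $\tau\in\cl C^+$, then $\nu=0$.
\end{lemma}

\begin{proof}
Fix $\tau_0\in\cl C^+$ and a uniformizer $\Pi$ of $D$ which anticommutes with it. The elements of $\cl C^+$ are the $a\tau_0+b\Pi$ with $b\in\Z_{p^2}=\Z_p[\tau_0]$, where $a\in1+p\Z_p$ is determined by $b$. In this coordinate the kernel is
\[ p^{1+2v_p(b-b')}=p+\sum_{j\geq1}(p^2-1)p^{2j-1}\,{\bf1}_{b+p^j\Z_{p^2}}(b'). \]
Sum the integral over representatives of the $p^2$ maximal subdiscs of $b+p^i\Z_{p^2}$, and subtract $p^2$ times its value at $b$. The result is zero, and the terms with $j\leq i$ cancel. Dividing by $(p^2-1)p^{2i+1}$ gives $\nu(b+p^i\Z_{p^2})\equiv0\bmod p^2$. So $\nu/p^2$ satisfies the same hypotheses as $\nu$, and $\nu=0$.
\end{proof}

\subsection{Passage to the definite algebra}

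\begin{prop}\label{switch}
Alternative (1) of Lemma \ref{dich2} never holds.
\end{prop}

\begin{proof}
Suppose that it holds for $(X,s)$. Choose $t_0\in\T$ vanishing outside $X^\circ$ but not on all of $X$. Every component of $t_0Ey_n^s$ in $J_n(H_c)\otimes\bar\Q_p$ is zero. So $t:=E^2t_0$ satisfies $ty_n^s=0$ in $J_n(H_c)\otimes\cl O$ for all $n$.

Let $B'$ be the definite algebra of discriminant $N^-p$, and $\cl M'$ the module of $\cl O$-valued measures on $B'^\times\backslash\wh B'^\times/\wh\Q^\times U$. Write $t$ as a limit of polynomials $t_j$ in the Hecke operators, each divisible by $E$. By compactness we may suppose that the $t_j$ converge on $\cl M'$ to an endomorphism $t'$. By Proposition \ref{components}(3), $t$ is non-zero at some $\pi$ of weight $2$ and cuspidal type. This $\pi$ transfers to $B'$, so $t'\neq0$.

The pairs formed by a supersingular point of $Y_0$ and an element of $\cl C^+$ acting on its formal group are parametrized by $B'^\times\backslash\wh B'^\times/\wh\Q^\times UT$. This parametrization is compatible with the Hecke operators away from $p$ and with the action of $\wh K^\times$ on CM points (see \cite{CJ}). Under it, $y_n$ reduces to a toric period $P'\in\cl M'_T$ for $(K,\chi)$, attached to an optimal embedding of conductor $c$. We claim that $t'P'=0$.

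Fix a supersingular point. It gives a map $\Spec A_n[1/p]\to Y_n$, which divides by $\cl O_{K_p}^\times$ and by the finite automorphism group of the point. The image $z_\tau$ of $Z_\tau$ is rational over $\cl W[1/p]$. The closure of the pullback of $t_jy_n$ is $\sum\nu_j(\upsilon)Z_\upsilon$, where $\nu_j$ is the pullback of $t_jP'$ to $\cl C^+$. For $\iota t_jy_n$ one replaces $\upsilon$ by $-\upsilon$, and $\deg(\tau+\upsilon)=1$ for $\tau,\upsilon\in\cl C^+$.

Let $\phi$ be a rational function on $Y_n$ over $\cl W[1/p]$, with no zero or pole at $z_\tau$. The divisor of $\phi$ on $\Spec A_n$ meets $Z_\tau$ with multiplicity $e\,v_p(\phi(z_\tau))\in e\Z$. By Lemma \ref{inter}, its vertical part has intersection zero with $Z_\tau-Z_{\tau'}$. Now fix $n$. For large $j$, the divisor $t_jy_n^s$ is an $\cl O$-linear combination of principal divisors over $H_c$ and of $p^{2n}$ times divisors over $H_c$. As $H_c$ is unramified at $p$, Lemma \ref{inter} gives
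\[ \int\bigl(\deg(\tau-\upsilon)-\deg(\tau'-\upsilon)\bigr)\,d\nu_j(\upsilon)\equiv0\pmod{p^{2n-2}}. \]
This holds for $\tau,\tau'\in\cl C^+$ outside a finite set, hence for all $\tau,\tau'$ by continuity. Let $j\to\infty$ and then $n\to\infty$. Lemma \ref{potential} proves the claim.

Let $N'$ be minimal with $N^-\mid N'\mid N$ such that $t'$ is non-zero on the quotient of $\cl M'$ of tame level $N'$. Choose an eigenspace $\cl M''$ of the Atkin--Lehner involution at $N'$ on this quotient with $t'\cl M''\neq0$. Being torsion-free, $t'\cl M''$ has positive rank. Apply Lemma \ref{count}, with $G_0=D^\times/\Q_p^\times$, to $\cl M''$ and $\cl M''/t'\cl M''$. In each even class of weights modulo $4$, we find $\gg Y^2$ eigenforms of weight at most $Y$, with trivial component at $p$, on which $t'\neq0$. By the minimality of $N'$, they correspond to newforms $g$ of level $N'p$.

The period $P'$ vanishes on these eigenforms, and it is evaluated on a test vector of Gross and Prasad (\cite{GP}). So $L(1/2,g\times\Ind\chi)=0$. In one of the two classes of weights, each constituent $\rho$ of $\Ind\chi$ gives root number $+1$. This contradicts Theorem \ref{weight} in the definite level $N'p$.
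\end{proof}

\begin{proof}[Proof of Theorem \ref{depth}(2) and (3)]
By the Gross--Zagier formula (\cite[Theorem 1.2]{YZZ}), alternative (2) of Lemma \ref{dich2} implies that the central derivative is non-zero. So the exceptional forms lie in a nowhere dense closed set, and Proposition \ref{components}(3) gives (2).

For (3), choose an imaginary quadratic field $K'$ in which $p$ is inert and all primes dividing $N$ or the conductor of $\eta$ split. Apply (2) to $K'$ and $\eta\circ\mathrm N_{K'/\Q}$. The resulting $L$-function is $L(s,g\times\eta)L(s,g\times\eta\epsilon_{K'})$.
\end{proof}

\section{Arithmetic applications to Hida families}\label{sec-hida}

We now prove Theorem \ref{main}. In (1) and (2) we may replace $c$ by the conductor of $\chi$.

\subsection{Orders of vanishing}

All but finitely many arithmetic primes $\p$ of weight $2$ have a wild character of conductor $p^m$ with $m\geq2$. For these, $f_\p^\dagger\in S(\theta_\p)$. Let $L$ be the field generated over $\Q(\boldsymbol\mu_{p^\infty})$ by $\boldsymbol\mu_{p-1}$ and the values of $\chi$. All conjugates of $f_\p^\dagger$ over $L$ lie in $S(\theta_\p)$. Each conclusion of Theorem \ref{depth} is invariant under this conjugation, by the algebraicity of central values and the Gross--Zagier formula. So if $f_\p^\dagger$ is an exception, then $[L(f_\p):L]$ is bounded independently of $\p$.

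Hida proved that in a non-CM family the degree of the Hecke field of $f_\p$ over $\Q(\boldsymbol\mu_{p^\infty})$ is unbounded on every infinite set of arithmetic primes of fixed weight (\cite[\S3]{Hi}). Hence only finitely many $f_\p^\dagger$ are exceptions. This proves (1) when $\chi^2\neq1$. When $\chi^2=1$, apply Theorem \ref{depth}(3) to $\eta$ and $\eta\epsilon_K$. The two orders of vanishing are then determined by the root numbers $w\eta(-N)$ and $w\eta\epsilon_K(-N)$, and their sum is $\delta(\chi)$.

\subsection{Selmer groups}

Take $\p$ as above, with order of vanishing $\delta(\chi)$. We claim that the Bloch--Kato Selmer group $H^1_f(H_c,V_\p^\dagger)^\chi$ has dimension $\delta(\chi)$.

If $\chi^2=1$, this is the theorem of Gross--Zagier and Kolyvagin--Logachev (\cite{KL}) for two twists of $f_\p^\dagger$, each of analytic rank at most one.

In the indefinite case, \cite{YZZ} gives a CM point with non-torsion $\chi$-component. For a non-CM form this implies that the $\chi$-part of the Mordell--Weil group has rank one and that of the Shafarevich--Tate group is finite (\cite[Theorem 3.2]{Ne2}).

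In the definite case with $\chi^2\neq1$ we use \cite[Theorem A]{Ne3}. For a non-CM weight $2$ form with trivial character, it says that a non-zero central value forces the Selmer group to vanish, provided that some $\gamma\in G_\Q$ is non-trivial on $K$ and has eigenvalues $\lambda_1,\lambda_2$ on $V_\p^\dagger$ with $\lambda_1^2=1\neq\lambda_2^2$. By ordinarity, an element of inertia at $p$ in the kernel of $\theta_\p$ has as eigenvalues $1$ and its cyclotomic character, which we may take of infinite order. Multiply it by an element of inertia at a prime dividing $D_K$ which is non-trivial on $K$. This gives $\gamma$, and proves the claim.

As $\p$ is not exceptional in the sense of \cite[\S5.6]{LV}, the Bloch--Kato group equals $\wt H^1_f(H_c,V_\p^\dagger)$. For every arithmetic prime there is an exact sequence (see the proof of \cite[Corollary 3.4.3]{Ho1})
\[ 0\to\wt H^1_f(H_c,{\bf T}^\dagger)_\p/\p\to\wt H^1_f(H_c,V_\p^\dagger)\to\wt H^2_f(H_c,{\bf T}^\dagger)_\p[\p]\to0. \]
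The two big modules are finitely generated, hence free at all but finitely many $\p$. At these primes the dimension of the $\chi$-part of the middle term is the rank of $\wt H^1_f(H_c,{\bf T}^\dagger)^\chi$. This proves (2).

\subsection{Big Heegner points}

Let $\chi$ have conductor $c$, and let $\p$ have weight $2$ and wild conductor $p^m$ with $m\geq2$. By construction, the specialization at $\p$ of the element in (3) is a non-zero multiple of the $f_\p$-component of the Galois orbit of the point $\wt P_{c,m}$ of \cite[\S4.2]{LV}, weighted by $\chi$ and the critical character. This is written out in \cite[\S\S3--5]{LV2} for $\chi={\bf1}$. Absorb the critical character in the form. The specialization becomes the value of the toric period of $f_\p^\dagger$ against $\chi^{\pm1}$ on a pure tensor $\bigotimes v_r$, or the Kummer image of the analogous value of the Heegner functional. By \cite[Theorems 1.2 and 1.4]{YZZ}, the functional is non-zero exactly when the central value, or derivative, is non-zero. It remains to see that each $v_r$ is a test vector.

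For $r\neq p$ the embedding is optimal of conductor $c$, so this follows from \cite{GP}. At $p$, embed $K_p$ by the map $\varphi_p^{(c,0)}$ of \cite[\S4.1]{LV}. It sends $\cl O_{K_p}$ into $\mathrm M_2(\Z_p)$, and the upper right entry is divisible by $p^m$ exactly on the order $\cl O_m:=\Z_p+p^m\cl O_{K_p}$. Let $G^0(p^m)\subset\mathrm{GL}_2(\Z_p)$ be the subgroup defined by this divisibility. The vector $v_p$ is the translate by $\mathrm{diag}(p^m,1)$ of the twisted newvector of $f_\p$. It spans the line on which $G^0(p^m)$ acts by $\theta_\p^{\pm1}$ of the ratio of the diagonal entries.

Use the model induced from the lower triangular subgroup $\bar B$, with the two characters in the matching order. There $v_p$ is supported on $\bar B\,G^0(p^m)=\bar B\,\cl O_m^\times$, and it is a non-zero constant on $\cl O_m^\times$. Since $\chi_p$ is unramified, the integral of $v_p\chi_p^{\pm1}$ over $K_p^\times/\Q_p^\times$ is non-zero. If $p$ is inert, this integral is the local functional. If $p$ splits, it is the restriction of that functional to the functions supported on the open orbit, because the characters at the two fixed points are ramified. So $v_p$ is a test vector.

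If $\delta(\chi)\leq1$, part (1) now gives infinitely many non-zero specializations, so the element is not torsion. If $\delta(\chi)=2$, then $\cl L(f_\infty/K,\chi)$ lies in infinitely many primes of height one, so it is zero. This proves (3). \qed

\end{document}
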